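\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{claim}[prop]{Claim}
\newtheorem{definition}[prop]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\La}{\Lambda}
\newcommand{\1}{\mathbf{1}}
\newcommand{\PP}{\mathsf{P}}
\newcommand{\QQ}{\mathsf{Q}}
\newcommand{\Ph}{\mathsf{P}^{\mathsf{h}}}
\newcommand{\Flip}{\mathsf{R}}
\newcommand{\Wire}{\mathsf{T}}
\newcommand{\en}{\mathsf{e}}
\newcommand{\fbeta}{\mathcal{F}_{\beta}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Gain}{\mathsf{Gain}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Rot}{\mathrm{Rot}}
\newcommand{\re}{\operatorname{Re}}
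\newcommand{\red}{\mathrm{r}}
\newcommand{\blue}{\mathrm{b}}
\newcommand{\bs}{\overline{\sigma}}

\begin{document}

\begin{abstract}
We prove that the pressure of the ferromagnetic XY model on $\Z^d$ is continuously differentiable at all positive temperatures, and that its free energy has a unique ergodic minimiser up to rotation of the spins. For nearest-neighbour couplings in dimension $d\geq3$, it follows that the spontaneous magnetisation is continuous and vanishes at the critical point. The proof combines displacement convexity for pairs of random currents with a cutting argument along infinite paths.
\end{abstract}
\title{The XY model has no first-order phase transition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction and main result}
\subsection{The XY model}
The XY model, or plane rotator, is a system of unit vectors $\sigma_x=e^{i\theta_x}$, one for each site $x$ of $\Z^d$, which tend to align. We fix couplings $J_{xy}=J_{yx}\geq0$, for $x\neq y$, which are invariant under translations and satisfy $\sum_yJ_{0y}<\infty$. The pairs with $J_{xy}>0$ form a set $E$ of \emph{edges}, and we assume that the graph $(\Z^d,E)$ is connected. The main example is the nearest-neighbour model, where $J_{xy}=\1_{|x-y|=1}$.

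Let $\beta>0$ be the inverse temperature. For a finite set $\La\subset\Z^d$, let $E(\La)$ be the set of edges with at least one endpoint in $\La$, and $E^\circ(\La)$ the set of edges with both endpoints in $\La$. For a subset $F$ of some $E(\La)$, we put
$$
U_F(\sigma):=\beta\sum_{\{x,y\}\in F}J_{xy}\re(\sigma_x\bs_y).
$$
The \emph{Gibbs measure in $\La$} with boundary condition $\tau$ sets $\sigma=\tau$ outside $\La$, and is given inside by
\begin{equation}\label{def:Gibbs}
d\mu_\La^\tau(\sigma):=\frac{1}{Z_\La(\tau)}\,e^{U_{E(\La)}(\sigma)}\,d\sigma_\La,
\end{equation}
where $d\sigma_\La$ is the uniform probability measure. A \emph{Gibbs state} is a law on spin configurations whose conditional distributions in all finite sets are given by \eqref{def:Gibbs}.

\subsection{The free state and the plus state}
Two Gibbs states have a special role. The \emph{plus state} $\mu^+$ is the limit of the measures \eqref{def:Gibbs} with $\tau\equiv1$. The \emph{free state} $\mu^0$ is the limit of the measures in which only the edges of $E^\circ(\La)$ are kept. Both limits exist and are translation invariant, by Ginibre's inequalities \cite{Gin}. The \emph{spontaneous magnetisation} and the \emph{critical point} are
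$$
m^*(\beta):=\mu^+_\beta(\sigma_0),\qquad \beta_c:=\inf\{\beta:\ m^*(\beta)>0\}.
$$
For the nearest-neighbour model in dimension $d\geq3$, Fr\"ohlich, Simon and Spencer \cite{FSS} proved that $\beta_c$ is finite. This transition is expected to be continuous.

\subsection{The XY free energy}
For a translation invariant law $\mu$, we let
$$
\en(\mu):=\frac12\sum_yJ_{0y}\,\mu(\re\sigma_0\bs_y),\qquad \fbeta(\mu):=-\beta\,\en(\mu)+\mathcal{E}(\mu),
$$
where $\mathcal{E}$ is the specific relative entropy with respect to independent uniform spins. The free energy $\fbeta$ is affine. Its minimisers are the translation invariant Gibbs states, and its minimum is $-p(\beta)$, where $p(\beta):=\lim|\La|^{-1}\log Z_\La(\tau)$ is the \emph{pressure} \cite[Chapter 15]{Geo}. The function $p$ is convex, and a point where it is not differentiable is called a \emph{first-order transition}.

For the Ising model, the minimisers are completely understood. Lebowitz \cite{Leb} classified them at the points where $p$ is differentiable. Bodineau \cite{Bod} treated all $\beta>\beta_c$, and Aizenman, Duminil-Copin and Sidoravicius \cite{ADS} proved that $m^*(\beta_c)=0$. Raoufi \cite{Rao} excluded first-order transitions on all transitive amenable graphs, and the classification was extended to the scalar $\varphi^4$ model in \cite{GPPS}. These works use percolation representations that are specific to real-valued spins.

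For the XY model, Bricmont, Fontaine and Landau \cite{BFL} proved that the minimiser is unique when $m^*(\beta)=0$. Messager, Miracle-Sol\'e and Pfister \cite{MMP} and Fr\"ohlich and Pfister \cite{FP} classified the minimisers when $p$ is differentiable at $\beta$, that is, outside a countable set of temperatures. As far as we know, it has remained open in dimension $d\geq3$ whether this exceptional set is empty, and whether $m^*(\beta_c)=0$. Symmetry alone cannot give the answer: other rotation invariant ferromagnetic interactions do have first-order transitions \cite{ES}.

\subsection{Main result}
We denote by $\Rot_\phi$ the rotation of all spins by the angle $\phi$.

\begin{theorem}\label{theo:main}
For every $d\geq1$, the pressure is continuously differentiable on $(0,+\infty)$. For every $\beta>0$, the translation invariant Gibbs states are exactly the measures $\int\Rot_\phi\mu^+\,\lambda(d\phi)$, where $\lambda$ is a probability measure on the circle.
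\end{theorem}

Together with the infrared bound of \cite{FSS}, this yields:

\begin{coro}\label{coro:mag}
For the nearest-neighbour model in dimension $d\geq3$, the function $m^*$ is continuous on $(0,+\infty)$. In particular, $m^*(\beta_c)=0$.
\end{coro}

The method also applies to disordered ferromagnets, such as the XY model on the open edges of Bernoulli percolation.

\begin{theorem}\label{theo:random}
Let $(J_{xy})$ be random non-negative couplings with a translation invariant law, such that $\sum_yJ_{0y}$ is bounded by a constant. Assume that $(\Z^d,E)$ has almost surely at most one infinite component. Then for every $\beta>0$, almost surely, $\mu^0$ and $\mu^+$ agree on all rotation invariant observables. The quenched pressure $\lim|\La|^{-1}\E[\log Z_\La(1)]$ is continuously differentiable on $(0,+\infty)$.
\end{theorem}

We make no claim about Gibbs states that break translation invariance, or about spins with three or more components.

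\subsection{Elements of proof and plan of the paper}
We follow the scheme by which Erbar, Huesmann and Lebl\'e \cite{EHL} proved that the free energy of the one-dimensional log-gas has a unique minimiser. Mixing two minimisers of an affine functional gains nothing. They instead move the two minimisers halfway towards each other inside a large box, in the sense of McCann's displacement interpolation \cite{McC}. The entropy is convex along this motion, and a gain proportional to the volume contradicts minimality.

The XY interaction is not convex in the angles. We therefore interpolate in the dual variables, which are integer currents, and our gain comes from the entropy rather than from the energy.

\subsubsection*{Strategy of the proof}
Everything reduces to showing that
\begin{equation}\label{def:delta}
\delta:=\beta\left(\en(\mu^+)-\en(\mu^0)\right)
\end{equation}
is zero. Suppose that $\delta>0$.
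\begin{enumerate}
\item We superimpose a red current associated with $\mu^0$ and a blue current associated with $\mu^+$. We decompose their union into paths by wiring the strands at random at each vertex. There is more blue than red, and the excess is carried by infinite paths along which one colour dominates. We call them \emph{drifting lines}.
\item We exchange the two currents along each path with probability $\frac12$. This is our half-interpolate. By convexity of the entropy, it minimises the free energy of the pair up to a boundary term.
\item If there were a drifting line and another infinite path, resampling the wirings of the half-interpolate would give a gain proportional to the volume. Hence the whole excess is carried by a single line, which has positive density.
\item Exchanging the currents along a finite piece of this line changes the number of blue strands by a macroscopic amount, and creates only two sources. Sources correspond to an observable of modulus one, which cannot change the energy density of $\mu^+$. This is the contradiction.
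\end{enumerate}

Several ingredients come from earlier work. The wired double current and the switching of its paths are, up to conventions, those of van Engelenburg and Lis \cite{EL}. Steps (2) and (3) adapt the \emph{chain swapping} of Chandgotia, Sheffield and Wolfram \cite{CSW} for three-dimensional dimers, which descends from Sheffield's cluster swapping \cite{She}. They swap infinite paths that have a non-zero spatial slope, and contradict the Gibbs property. Such paths have zero density, whereas a drifting line need not, which is why we need Step (4). The entropy estimate is a case of the argument of Lanford and Ruelle \cite{LR}. The passage from $\delta=0$ to the classification is due to \cite{MMP,FP}, and Corollary \ref{coro:mag} uses the infrared bound as in \cite{ADS}.

\subsubsection*{Plan of the paper}
\begin{itemize}
\item In Section \ref{sec:currents}, we construct the infinite-volume currents.
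\item In Section \ref{sec:paths}, we introduce the wirings, the paths and their drift.
\item In Section \ref{sec:displacement}, we define the interpolation and bound its entropy.
\item In Section \ref{sec:interpolate}, we estimate the gain, and show that a drifting line is alone.
\item In Section \ref{sec:cut}, we study the effect of cutting a line.
\item In Section \ref{sec:conclusion}, we prove Theorem \ref{theo:main} and Corollary \ref{coro:mag}.
\item In Section \ref{sec:random}, we treat random couplings.
\item Appendix \ref{sec:annex} contains the proof of the correlation inequality that we use.
\end{itemize}

\subsection{Preliminary definitions and notation}
\subsubsection*{Notation}
\begin{itemize}
\item The sets $\La,\La',K$ are finite subsets of $\Z^d$, and limits $\La\uparrow\Z^d$ are taken along centred cubes.
\item We let $J(\partial\La):=\sum_{x\in\La,\,y\notin\La}J_{xy}$. Summability gives $J(\partial\La)=o(|\La|)$.
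\item A \emph{charge} is a finitely supported function $q:\Z^d\to\Z$. We write $\sigma^q:=\prod_x\sigma_x^{q(x)}$, and we call $q$ \emph{neutral} if $\sum_xq(x)=0$.
\item The symbol $\#$ stands for $0$ or $+$. The finite-volume measures that define $\mu^\#$ are denoted by $\mu^\#_\La$.
\item We write $\Ent[\,\cdot\,|\,\cdot\,]$ for the relative entropy.
\end{itemize}

\subsubsection*{Correlation inequalities}
Consider a finite system with non-negative couplings, in which some spins may be frozen to the value $1$. Ginibre's inequalities \cite{Gin} state that the expectation of $\sigma^q$ is real and non-negative, and that it does not decrease when a coupling is raised or one more spin is frozen. Thus, for $q$ supported in $\La$,
\begin{equation}\label{Ginibre}
0\leq\mu^0_\La(\sigma^q)\leq\mu^0(\sigma^q)\leq\mu^+(\sigma^q)\leq\mu^+_\La(\sigma^q),
\end{equation}
and in particular $\delta\geq0$. As monotone limits of continuous non-decreasing functions, $\beta\mapsto\mu^0_\beta(\sigma^q)$ is left-continuous and $\beta\mapsto\mu^+_\beta(\sigma^q)$ is right-continuous.

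The next lemma is essentially contained in \cite{MMP}. We prove it in Appendix \ref{sec:annex}.

\begin{lemma}[Comparison with the plus state]\label{lem:MMP}
Let $\mu$ be a Gibbs state.
\begin{enumerate}
\item For every charge $q$, we have $|\mu(\sigma^q)|\leq\mu^+(\sigma^q)$.
\item The state $\mu^+$ is trivial on the tail $\sigma$-algebra.
\item Assume that $\re\mu(\sigma_x\bs_y)=\mu^+(\sigma_x\bs_y)$ for every edge $\{x,y\}$. Then $\mu(\sigma^q)=\mu^+(\sigma^q)$ for all $q$ in the group generated by the charges $\1_x-\1_y$, $\{x,y\}\in E$.
\end{enumerate}
\end{lemma}
Since the graph is connected, the group in (3) consists of all neutral charges.

\section{Definition of the currents}\label{sec:currents}
\subsection{Currents and their weights}
\begin{definition}[Currents]
A \emph{current} on $E(\La)$ is a family $n=(n_{x\to y})$ of non-negative integers with finite sum, indexed by the oriented edges of $E(\La)$. We think of $n_{x\to y}$ as a number of \emph{strands} going from $x$ to $y$, and we let $|n|_F$ be the number of strands on a set $F$ of edges. The \emph{sources} and the \emph{weight} of $n$ are
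$$
\partial n:=\sum_{x\to y}n_{x\to y}(\1_x-\1_y),\qquad w(n):=\prod_{x\to y}\frac{(\beta J_{xy}/2)^{n_{x\to y}}}{n_{x\to y}!}.
$$
\end{definition}
Expanding the exponential gives the absolutely convergent series
\begin{equation}\label{expansion}
e^{U_{E(\La)}(\sigma)}=\sum_nw(n)\,\sigma^{\partial n},\qquad Z_\La(1)=\sum_{n:\ \partial n=0\text{ on }\La}w(n).
\end{equation}

\begin{lemma}[The boundary weights]\label{lem:boundary}
For a charge $r$, let $a^\#_\La(r):=\mu^\#\big(\sigma^re^{-U_{E(\La)}}\big)$. Then $a^\#_\La(r)=0$ unless $r$ vanishes on $\La$, and
\begin{equation}\label{bounda}
0\leq a^\#_\La(r)\leq\frac{e^{2\beta J(\partial\La)}}{Z_\La(1)}.
\end{equation}
\end{lemma}
\begin{proof}
Conditioning on the spins outside $\La$, we get
$$
a^\#_\La(r)=\mu^\#\Big(Z_\La(\sigma)^{-1}\int\sigma^r\,d\sigma_\La\Big).
$$
The inner integral is zero unless $r$ vanishes on $\La$. A change of boundary condition modifies $U_{E(\La)}$ by at most $2\beta J(\partial\La)$, which gives the upper bound.

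For the lower bound, let $E'$ be the set of edges used by $\mu^\#_{\La'}$. Then $a^\#_\La(r)$ is the limit, as $\La'\uparrow\Z^d$, of $\mu^\#_{\La'}(\sigma^re^{-U_{E(\La)\cap E'}})$. This is a positive multiple of the expectation of $\sigma^r$ in the system where the edges of $E(\La)$ are removed, so it is non-negative.
\end{proof}

\subsection{Infinite-volume currents}
For a charge $q$, we define a non-negative measure on the currents on $E(\La)$ by
\begin{equation}\label{def:rho}
\rho^\#_{\La,q}(n):=w(n)\,a^\#_\La(\partial n-q).
\end{equation}
Expanding as in \eqref{expansion}, we find for any bounded family $(t_{x\to y})$ that
\begin{equation}\label{generating}
\sum_n\rho^\#_{\La,q}(n)\prod_{x\to y}t_{x\to y}^{\,n_{x\to y}}
=\mu^\#\Big(\sigma^{-q}\exp\Big(\frac\beta2\sum_{x\to y}J_{xy}(t_{x\to y}-1)\sigma_x\bs_y\Big)\Big),
\end{equation}
where $x\to y$ runs over the oriented edges of $E(\La)$. In particular, $\rho^\#_{\La,q}$ has total mass $\mu^\#(\sigma^{-q})\leq1$.

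For $q=0$, these measures are probability measures, and \eqref{generating} shows that they are consistent as $\La$ grows. They define a translation invariant random current $n^\#$ on $E$. It has finitely many strands at each vertex, and no sources. Differentiating \eqref{generating}, we obtain
\begin{equation}\label{moments}
\E[n^\#_{x\to y}]=\frac{\beta J_{xy}}2\,\mu^\#(\sigma_x\bs_y),\qquad
\E\big[|n^\#|_{E^\circ(\La)}^2\big]=O(|\La|^2).
\end{equation}

\begin{lemma}[Sources do not change the energy density]\label{lem:concentration}
Let $F:=E^\circ(\La)$ and
$$
b_\La:=\mu^+(U_F),\qquad V_\La:=\Var_{\mu^+}(U_F)+\beta\sum_{\{x,y\}\in F}J_{xy}.
$$
Then $V_\La=o(|\La|^2)$, and for every $\La'\supset\La$ and every charge $q$,
\begin{equation}\label{concentration}
\sum_n\rho^+_{\La',q}(n)\,\big(|n|_F-b_\La\big)^2\leq V_\La.
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{generating}, the integral of $t^{|n|_F}$ is $\mu^+(\sigma^{-q}e^{(t-1)U_F})$. Differentiating twice at $t=1$, we see that the left-hand side of \eqref{concentration} equals
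$$
\mu^+\Big(\sigma^{-q}\big[(U_F-b_\La)^2+U_F\big]\Big).
$$
Since $|\sigma^{-q}|=1$, this is at most $V_\La$.

Next, $U_F$ is within $\beta J(\partial\La)$ of $\sum_{x\in\La}u_x$, where $u_x:=\frac\beta2\sum_yJ_{xy}\re\sigma_x\bs_y$. The $u_x$ are bounded. As $|x|\to\infty$, the terms of $u_x$ that involve a given finite set tend to zero uniformly. Since $\mu^+$ is tail trivial, the covariance of $u_0$ and $u_x$ tends to $0$. By translation invariance, $V_\La=o(|\La|^2)$.
\end{proof}

\section{Paths and drift}\label{sec:paths}
\subsection{The wired double current}
\begin{definition}[Configurations]
A \emph{configuration} $\omega$ consists of the following data.
\begin{itemize}
\item For each edge $e$, a list of $M_e\geq0$ strands. Each strand has an orientation and a colour, red or blue. Finitely many strands touch each vertex, and at each vertex each colour has as many incoming strands as outgoing ones. We let $N_x$ be the total number of strands that start at $x$.
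\item For each vertex $x$, a \emph{wiring}: a bijection from the $N_x$ incoming strands to the $N_x$ outgoing strands, with no condition on the colours.
\end{itemize}
A strand is identified by its edge and its rank in the list. We let $\omega_\La$ consist of the strands on $E(\La)$ and the wirings at the vertices of $\La$. We let $\Omega_\La$ be the countable set of all such data for which both colours are balanced at the vertices of $\La$.
\end{definition}

We define a translation invariant law $\PP$ on configurations as follows. The red strands are given by $n^0$ and the blue strands by an independent $n^+$. Given the strands, their order on each edge and the wiring at each vertex are uniform and independent.

For $\eta\in\Omega_\La$, let $\eta^\red,\eta^\blue$ be the red and blue currents. By \eqref{def:rho}, the law $\PP_\La$ of $\omega_\La$ is
\begin{equation}\label{lawP}
\PP_\La(\eta)=W(\eta)\,a^0_\La(\partial\eta^\red)\,a^+_\La(\partial\eta^\blue),\qquad
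W(\eta):=\prod_{e\in E(\La)}\frac{(\beta J_e/2)^{M_e}}{M_e!}\prod_{x\in\La}\frac1{N_x!}.
\end{equation}
Note that $W(\eta)$ depends only on the numbers $M_e$, since $2N_x=\sum_{e\ni x}M_e$.

\subsection{Paths and flips}
The wirings give each strand a successor and a predecessor. The orbits of the successor map are the \emph{paths} of $\omega$. A finite path is a \emph{loop}, and a bi-infinite path is a \emph{line}.

In the same way, the wirings in $\La$ split the strands of $\eta\in\Omega_\La$ into \emph{$\La$-paths}. A $\La$-path is either closed, or starts and ends outside $\La$.

\begin{definition}[Flips]
To \emph{flip} a strand is to reverse its orientation and change its colour. To flip a path, or a $\La$-path, is to flip all its strands, keeping the same pairs of strands wired together.
\end{definition}

Flipping a strand that goes from $x$ to $y$ has the following effect, whatever its colour:
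\begin{equation}\label{flipsources}
\text{the red sources and the blue sources both increase by }\1_y-\1_x.
\end{equation}
These changes telescope along a path. Hence flipping a path gives a configuration. Flipping a $\La$-path is an involution that stays in $\Omega_\La$ and preserves $W$. If the $\La$-path is closed, the flip also preserves the sources, so it preserves the weight \eqref{lawP}.

\subsection{The drift of a line}
We let $\xi(s):=+1$ if the strand $s$ is blue, and $\xi(s):=-1$ if it is red.

\begin{lemma}[Existence of the drift]\label{lem:drift}
Consider a translation invariant law on configurations with $\E[N_0]<\infty$. Almost surely, for every line $\gamma=(s_k)_{k\in\Z}$, the limits
\begin{equation}\label{def:drift}
\lim_{k\to\infty}\frac1k\sum_{j=1}^k\xi(s_j),\qquad\lim_{k\to\infty}\frac1k\sum_{j=1}^k\xi(s_{-j})
\end{equation}
exist and are equal. We call their common value $v(\gamma)$ the \emph{drift} of $\gamma$. Moreover, the sum of $\xi(s)$ over the strands that start at $0$ and lie on a line of zero drift has expectation $0$.
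\end{lemma}
\begin{proof}
Consider pairs $(\omega,s)$ where $s$ starts at $0$, with the finite measure $f\mapsto\E[\sum_sf(\omega,s)]$. Let $\Theta$ replace $s$ by its successor, and then translate so that the new strand starts at $0$. This map is invertible. It preserves the measure, because translation invariance gives
$$
\E\sum_{s\text{ from }0}f(\Theta(\omega,s))
=\sum_y\E\sum_{\substack{t\text{ from }0,\\ \text{predecessor of }t\text{ from }-y}}f(\omega,t)
=\E\sum_{t\text{ from }0}f(\omega,t).
$$
By Birkhoff's theorem, the averages of $\xi$ along $\Theta$ and along $\Theta^{-1}$ both converge to the conditional expectation of $\xi$ given the invariant sets. This proves the first statement. The second follows because lying on a line of zero drift is an invariant property.
\end{proof}

A line is \emph{drifting} if $v(\gamma)\neq0$. Flipping a line changes its drift into the opposite one.

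\begin{lemma}[The excess is carried by drifting lines]\label{lem:excess}
We have
$$
\E_\PP\Big[\sum_{s\text{ from }0}\xi(s)\,\1_{s\text{ lies on a drifting line}}\Big]=\delta.
$$
\end{lemma}
\begin{proof}
Without the indicator, the expectation is $\delta$ by \eqref{moments}. Lines of zero drift contribute $0$ by Lemma \ref{lem:drift}. It remains to treat the loops.

Fix an edge $e\in E(\La)$ and a rank $k$. On the event that the strand $(e,k)$ exists and lies on a closed $\La$-path, flipping this $\La$-path is an involution that preserves $\PP_\La$ and changes the sign of $\xi(e,k)$. We sum over $k$ and let $\La\uparrow\Z^d$. The sum of $\xi$ over the strands of $e$ that lie on loops thus has mean zero. By translation invariance, the contribution of the loop strands that start at $0$ is half the sum of these means over $e\ni0$.
\end{proof}

\section{Displacement convexity}\label{sec:displacement}
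\subsection{The half-interpolate}
\begin{definition}[Half-interpolate]
Let $\Flip_\La$ be the Markov kernel on $\Omega_\La$ that flips each $\La$-path with probability $\frac12$, independently. Let $\Ph$ be the law obtained from $\PP$ by flipping each path with probability $\frac12$, independently.
\end{definition}
The law $\Ph$ is translation invariant and has the same numbers $N_x$ as $\PP$, so Lemma \ref{lem:drift} applies to it.

To see why it is a midpoint, read the blue current backwards. A flip then moves one unit of current from one colour to the other, and leaves their sum unchanged. After the random flips, the conditional mean of each current is the average of the two original ones.

\subsection{Convexity of the entropy}
In view of \eqref{expansion},
$$
\QQ_\La(\eta):=\frac{W(\eta)}{Z_\La(1)^2}
$$
is a probability measure on $\Omega_\La$. It is the wired double current when both colours have the boundary condition $\tau\equiv1$. The relative entropy with respect to $\QQ_\La$ measures how far a law is from minimising the free energy of the pair in $\La$.

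\begin{prop}[Displacement convexity]\label{prop:convexity}
We have
\begin{equation}\label{convexity}
\Ent\big[\PP_\La\Flip_\La\,\big|\,\QQ_\La\big]\leq\Ent\big[\PP_\La\,\big|\,\QQ_\La\big]\leq4\beta J(\partial\La).
\end{equation}
\end{prop}
\begin{proof}
Flips preserve $W$ and the partition of the strands into $\La$-paths. Thus $\Flip_\La$ replaces a measure by its average over classes on which $\QQ_\La$ is constant, and the first inequality follows from the convexity of $u\mapsto u\log u$. The second holds because $\PP_\La\leq e^{4\beta J(\partial\La)}\QQ_\La$, by \eqref{lawP} and \eqref{bounda}.
\end{proof}

\section{The interpolate process}\label{sec:interpolate}
\subsection{The gain is proportional to the volume}
\begin{definition}[Gain]
Let $\Wire_K$ be the Markov kernel that keeps the strands and resamples the wirings at the vertices of $K$, uniformly and independently. For a law $\nu$ on $\Omega_K$, we let
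$$
\Gain_K(\nu):=\Ent[\nu\,|\,\nu\Wire_K].
$$
\end{definition}
This is the entropy that is gained by resampling the wirings. It is lower semi-continuous in $\nu$ for the total variation distance, since the relative entropy is jointly lower semi-continuous.

\begin{lemma}[The gain is extensive]\label{lem:extensive}
For every cube $K$,
$$
\liminf_{\La\uparrow\Z^d}\frac1{|\La|}\Ent\big[\PP_\La\Flip_\La\,\big|\,\QQ_\La\big]\geq\frac{\Gain_K(\Ph_K)}{|K|}.
$$
\end{lemma}
\begin{proof}
Let $\nu:=\PP_\La\Flip_\La$, and let $K_1,K_2,\dots$ be disjoint translates of $K$ in $\La$. Under $\QQ_\La$, the wirings are independent and uniform given the strands. By the chain rule, $\Ent[\nu|\QQ_\La]$ is at least the average relative entropy of the wirings given all the strands. Relative entropy with respect to a product measure is superadditive, so we may split this quantity over the $K_i$. In the $i$-th term we then forget the strands outside $E(K_i)$, which can only decrease it. We obtain
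\begin{equation}\label{superadd}
\Ent[\nu\,|\,\QQ_\La]\geq\sum_i\Gain_{K_i}(\nu_{K_i}).
\end{equation}

We now compare $\nu_{K_i}$ with $\Ph_{K_i}$. The two laws can be coupled so as to agree whenever the paths and the $\La$-paths induce the same partition of the strands on $E(K_i)$. There are finitely many such strands, and two strands of the same path are joined by a finite piece of it. So, if $K_i$ is at distance at least $r$ from the complement of $\La$, the partitions differ with probability at most $\varepsilon(r)$, where $\varepsilon(r)\to0$. By translation invariance, $\varepsilon(r)$ can be chosen independent of $i$ and $\La$.

Let $g<\Gain_K(\Ph_K)$. By lower semi-continuity, there is $r$ such that $\Gain_{K_i}(\nu_{K_i})\geq g$ for all these $K_i$. We can fit $(1-o(1))|\La|/|K|$ of them in $\La$, and \eqref{superadd} gives the result.
\end{proof}

\subsection{Two lines give a positive gain}
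\begin{lemma}[Positivity of the gain]\label{lem:positive}
Assume that, with positive $\PP$-probability, there are two distinct lines of which at least one is drifting. Then $\Gain_K(\Ph_K)>0$ for some cube $K$.
\end{lemma}

We first bring the two lines together by a local modification.

\begin{claim}[Making the lines meet]\label{claim:meet}
Under this assumption, with positive $\PP$-probability, the origin is visited by a drifting line and by another line.
\end{claim}
\begin{proof}
The graph is connected, and there are countably many choices for each of the following objects. We may thus fix a self-avoiding path $x_0,\dots,x_k$ of the graph, a set $\La$ that contains it, an element $\eta\in\Omega_\La$ and a strand $s$ of $\eta$ starting at $x_0$, such that the event
$$
A:=\{\omega_\La=\eta,\ s\text{ lies on a drifting line, and another line visits }x_k\}
$$
has positive probability. If $k=0$, we conclude by translation invariance.

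Otherwise, we append two red strands of opposite orientations to the list of each edge $\{x_i,x_{i+1}\}$. We wire them so that, just before the strand $s$, its line makes the detour
$$
x_0\to x_1\to\dots\to x_k\to\dots\to x_1\to x_0.
$$
No other connection is changed. This turns $\eta$ into some $\tilde\eta\in\Omega_\La$ with the same sources, and it adds no strand at a vertex outside $\La$. Formula \eqref{lawP}, applied in every $\La'\supset\La$, shows that replacing $\eta$ by $\tilde\eta$ multiplies probabilities by the constant $W(\tilde\eta)/W(\eta)>0$. The image of $A$ therefore has positive probability. A finite detour does not change the drift, so on this image $x_k$ is visited by a drifting line and by another line.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:positive}]
On the event of Claim \ref{claim:meet}, let $\gamma_1\neq\gamma_2$ be lines that visit $0$, with $v(\gamma_1)\neq0$. They are flipped independently, and the two possible drifts of the first line are distinct. Hence, with positive $\Ph$-probability, the origin is visited by two lines with different drifts $v_1\neq v_2$.

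Choose one passage of each of these two lines through $0$, and exchange the two outgoing strands in the wiring at $0$. This creates a line whose past is that of the first line and whose future is that of the second. Its two limits \eqref{def:drift} are $v_2$ and $v_1$. So, if we start from $\Ph$ and resample the wiring at $0$ uniformly, there is with positive probability a line for which the two limits differ. Under $\Ph$ this event has probability zero, by Lemma \ref{lem:drift}. Therefore $\Ph\Wire_{\{0\}}\neq\Ph$.

These two laws must differ on $\Omega_K$ for some cube $K\ni0$. Since $\Wire_K\Wire_{\{0\}}=\Wire_K$, we get $\Ph_K\Wire_K\neq\Ph_K$, which means that the gain is positive.
\end{proof}

\subsection{A drifting line is alone}
\begin{prop}\label{prop:alone}
$\PP$-almost surely, if there is a drifting line, then it is the only line.
\end{prop}
\begin{proof}
Otherwise, by Lemmas \ref{lem:positive} and \ref{lem:extensive}, the left-hand side of \eqref{convexity} would be at least a positive multiple of $|\La|$ for large cubes. The right-hand side is $o(|\La|)$.
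\end{proof}

\section{Cutting a line}\label{sec:cut}
The interpolation gives no information about a single line, since flipping it may simply exchange the two states. We now flip only a finite piece of it.

\begin{definition}[Cuts]
Fix $\La$ and an integer $\kappa\geq1$. A \emph{cut} is a pair $(s,t)$ of strands such that:
\begin{itemize}
\item $s$ and $t$ lie on the same line, and $s$ comes before $t$;
\item $s$ and $t$ start at distinct vertices $x$ and $y$ of $\La$, with $N_x,N_y\leq\kappa$.
\end{itemize}
Its \emph{segment} is the piece of the line from $s$ included to $t$ excluded. We let $B$ be the number of blue strands on $E^\circ(\La)$, and $B^{s,t}$ the same number after the strands of the segment have been flipped.
\end{definition}

\begin{prop}[Cuts do not change the energy density]\label{prop:cut}
With the notation of Lemma \ref{lem:concentration},
\begin{equation}\label{cutbound}
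\E_\PP\Big[\sum_{\text{cuts }(s,t)}\big(B^{s,t}-b_\La\big)^2\Big]\leq(\kappa+1)^2\,|\La|^2\,V_\La.
\end{equation}
\end{prop}
\begin{proof}
Fix $x\neq y$ in $\La$ and a set $\La'\supset\La$. We consider the cuts from $x$ to $y$ whose segment visits only vertices of $\La'$. By monotone convergence, it is enough to bound their contribution by $(\kappa+1)^2V_\La$.

For such a cut, $s$ comes before $t$ on a $\La'$-path that is not closed. The contribution is therefore at most
\begin{equation}\label{triples}
\sum_{(\eta,s,t)}\PP_{\La'}(\eta)\,\big(B^{s,t}-b_\La\big)^2.
\end{equation}
Here $\eta\in\Omega_{\La'}$ satisfies $N_x,N_y\leq\kappa$, and $s,t$ start at $x,y$ and appear in this order on a non-closed $\La'$-path of $\eta$.

\smallskip
\emph{Step 1: the sources.} Let $\zeta$ be the family of lists of coloured oriented strands obtained from $\eta$ by flipping the segment and forgetting the wirings. Let $q:=\1_y-\1_x$. By \eqref{flipsources},
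$$
\partial\zeta^\red=\partial\eta^\red+q,\qquad\partial\zeta^\blue=\partial\eta^\blue+q.
$$
The numbers $M_e$ are unchanged, and they determine the $N_z$. So \eqref{lawP} reads
\begin{equation}\label{weightzeta}
\PP_{\La'}(\eta)=\pi(\zeta)\prod_{z\in\La'}\frac1{N_z!},\qquad
\pi(\zeta):=a^0_{\La'}(\partial\zeta^\red-q)\,a^+_{\La'}(\partial\zeta^\blue-q)\prod_e\frac{(\beta J_e/2)^{M_e}}{M_e!}.
\end{equation}

\emph{Step 2: the number of preimages.} We count the triples that give the same $\zeta$, by recording at each vertex which strands were wired together in $\eta$.
\begin{itemize}
\item At $z\notin\{x,y\}$, these pairs form a bijection from the incoming to the outgoing strands of $\zeta$. There are $N_z!$ possibilities.
\item At $x$, the family $\zeta$ has $N_x+1$ incoming and $N_x-1$ outgoing strands. We record two incoming strands, namely $s$ and its former predecessor, and a bijection between the remaining ones. There are $(N_x+1)N_x(N_x-1)!=(N_x+1)!$ possibilities.
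\item At $y$, we record two outgoing strands, namely $t$ and its former predecessor, and a bijection between the remaining ones. There are $(N_y+1)!$ possibilities.
\end{itemize}
These records determine the triple: we find the segment by following the pairs from $s$ until we reach $t$, and we flip it back. In view of \eqref{weightzeta}, the triples that give $\zeta$ have total weight at most $(\kappa+1)^2\pi(\zeta)$.

\smallskip
\emph{Step 3: summation.} The sum of $\pi(\zeta)$ over the lists with given currents $\zeta^\red=n$ and $\zeta^\blue=n'$ is $\rho^0_{\La',q}(n)\,\rho^+_{\La',q}(n')$. All these weights are non-negative, so \eqref{triples} is at most
$$
(\kappa+1)^2\Big(\sum_n\rho^0_{\La',q}(n)\Big)\Big(\sum_{n'}\rho^+_{\La',q}(n')\big(|n'|_{E^\circ(\La)}-b_\La\big)^2\Big).
$$
The first sum is at most $1$, and the second is at most $V_\La$ by \eqref{concentration}.
\end{proof}

\section{Conclusion: proof of Theorem \ref{theo:main}}\label{sec:conclusion}
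\subsection{The free and plus states have the same energy}
\begin{prop}\label{prop:delta}
For every $\beta>0$, we have $\delta=0$.
\end{prop}
\begin{proof}
Assume that $\delta>0$, and let $\La$ be a large cube. By Proposition \ref{prop:alone}, there is at most one drifting line. Let $H$ be the sum of $\xi$ over its strands on $E^\circ(\La)$, with $H:=0$ if there is no drifting line. We call a strand \emph{heavy} if it starts at a vertex $x\in\La$ with $N_x>\kappa$.

\begin{claim}[A good event]\label{claim:good}
There are $c>0$ and $\kappa$ such that, for all large cubes $\La$, the following three properties hold simultaneously with probability at least $c$:
$$
H\geq\frac{\delta|\La|}2,\qquad|B-b_\La|\leq\frac{\delta|\La|}{40},\qquad\text{at most }\frac{\delta|\La|}{40}\text{ strands are heavy}.
$$
\end{claim}
\begin{proof}[Proof of Claim \ref{claim:good}]
By \eqref{moments}, the mean number of strands going from $\La$ to its complement is at most $\beta J(\partial\La)$. Lemma \ref{lem:excess} thus gives $\E[H]=(\delta+o(1))|\La|$. We also have $\E[H^2]=O(|\La|^2)$, again by \eqref{moments}. Since
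$$
\E[H]\leq\frac{\delta|\La|}2+\E[H^2]^{1/2}\,\PP\Big(H\geq\frac{\delta|\La|}2\Big)^{1/2},
$$
the first property has probability at least $3c$, for some $c>0$ that does not depend on $\kappa$ or on the large cube $\La$.

By \eqref{concentration} with $q=0$, the second property fails with probability $o(1)$. The mean number of heavy strands is $|\La|\,\E[N_0\1_{N_0>\kappa}]$. By Markov's inequality, we can fix $\kappa$ so that the third property fails with probability at most $c$.
\end{proof}

We work on this event, and put $\ell:=\lfloor\delta|\La|/8\rfloor$. For large $\La$, we have $H\geq4\ell$ and $\delta|\La|/40\leq\ell/4$.

Let $s_1,\dots,s_k$ be the strands of the drifting line that lie on $E^\circ(\La)$, in their order along the line, and let $H_j:=\sum_{i<j}\xi(s_i)$. This sequence moves by steps $\pm1$ from $H_1=0$ to $H_{k+1}=H$. We call $s_j$ \emph{early} if $j$ is the first hitting time of one of the levels $0,\dots,\ell-1$. We call it \emph{late} if $j$ is the first hitting time of one of the levels $3\ell,\dots,4\ell-1$. There are $\ell$ strands of each kind, and the early ones come before the late ones.

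At least $3\ell/4$ strands of each kind are not heavy. An early strand that is not heavy shares its starting vertex with at most $\kappa$ strands. Hence, for large $\La$, at least
$$
\frac{3\ell}4\Big(\frac{3\ell}4-\kappa\Big)\geq\frac{\ell^2}2
$$
pairs $(s_i,s_j)$, with $s_i$ early and $s_j$ late, are cuts. For each of them,
$$
B^{s_i,s_j}=B-(H_j-H_i)\leq b_\La+\frac\ell4-2\ell\leq b_\La-\ell.
$$
The left-hand side of \eqref{cutbound} is therefore at least $c\ell^4/2$, which is of order $|\La|^4$. By Lemma \ref{lem:concentration}, the right-hand side is $o(|\La|^4)$. This is a contradiction.
\end{proof}

\subsection{The pressure and the Gibbs states}
\subsubsection*{Differentiability}
By Proposition \ref{prop:delta}, the functions $\beta\mapsto\en(\mu^0_\beta)$ and $\beta\mapsto\en(\mu^+_\beta)$ coincide. The first is left-continuous and the second is right-continuous, so their common value $\en(\beta)$ is continuous.

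Let $Z^0_\La$ be the partition function of $\mu^0_\La$. By \eqref{Ginibre},
$$
\partial_\beta\log Z^0_\La\leq|\La|\,\en(\beta),\qquad\partial_\beta\log Z_\La(1)\geq|\La|\,\en(\beta)-J(\partial\La).
$$
Both logarithms vanish at $\beta=0$, and they differ by at most $\beta J(\partial\La)$. It follows that
\begin{equation}\label{pressure}
p(\beta)=\int_0^\beta\en(u)\,du,
\end{equation}
so $p$ is continuously differentiable.

\subsubsection*{Classification}
Let $\mu$ be a translation invariant Gibbs state at $\beta$. It minimises $\fbeta$, so for all $\beta'>0$,
$$
p(\beta')\geq-\mathcal{F}_{\beta'}(\mu)=p(\beta)+(\beta'-\beta)\,\en(\mu).
$$
Thus $\en(\mu)=p'(\beta)=\en(\mu^+)$. By Lemma \ref{lem:MMP}(1), this forces $\re\mu(\sigma_x\bs_y)=\mu^+(\sigma_x\bs_y)$ on every edge. By Lemma \ref{lem:MMP}(3), the two states agree on $\sigma^q$ for all neutral $q$. Averaging over rotations annihilates all the other monomials, so
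$$
\frac1{2\pi}\int_0^{2\pi}\Rot_\phi\mu\,d\phi=\frac1{2\pi}\int_0^{2\pi}\Rot_\phi\mu^+\,d\phi.
$$
The state $\mu^+$ is tail trivial, hence ergodic. If $\mu$ is ergodic too, both sides are ergodic decompositions of the same measure, and by uniqueness $\mu=\Rot_\phi\mu^+$ for some $\phi$. The general case follows because the ergodic components of a translation invariant Gibbs state are Gibbs states \cite[Chapter 14]{Geo}. Conversely, every mixture of the $\Rot_\phi\mu^+$ is a translation invariant Gibbs state. This proves Theorem \ref{theo:main}. \qed

\subsection{Proof of Corollary \ref{coro:mag}}
The function $m^*$ is non-decreasing and right-continuous, so we only need left-continuity.

We use the infrared bound \cite{FSS} in the following form. For the nearest-neighbour model with $d\geq3$, let $\mu^{\mathrm{per}}_\beta$ be a limit point of the Gibbs measures on even tori. Then the Fourier transform of $x\mapsto\mu^{\mathrm{per}}_\beta(\sigma_0\bs_x)$ is the sum of an atom at $0$ and of a density bounded by
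$$
\frac{C_d}{\beta\sum_{j=1}^d(1-\cos k_j)},
$$
which is integrable on $[-\pi,\pi]^d$.

Let $S_\La:=|\La|^{-1}\sum_{x\in\La}\sigma_x$. By Theorem \ref{theo:main}, the rotation invariant observable $|S_\La|^2$ has the same mean under $\mu^{\mathrm{per}}_\beta$, $\mu^0_\beta$ and $\mu^+_\beta$. Since $\mu^+_\beta$ is ergodic, this mean tends to $m^*(\beta)^2$ as $\La\uparrow\Z^d$, which identifies the mass of the atom. Therefore, for all $\beta>0$,
\begin{equation}\label{infrared}
m^*(\beta)^2\leq\mu^0_\beta(|S_\La|^2)\leq m^*(\beta)^2+\frac{\varepsilon_\La}\beta,
\end{equation}
where $\varepsilon_\La$ does not depend on $\beta$, and tends to $0$ by dominated convergence.

Using \eqref{infrared} and the left-continuity of the free state, we get
$$
m^*(\beta)^2\leq\mu^0_\beta(|S_\La|^2)=\lim_{\beta'\uparrow\beta}\mu^0_{\beta'}(|S_\La|^2)\leq\lim_{\beta'\uparrow\beta}m^*(\beta')^2+\frac{\varepsilon_\La}\beta.
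$$
Letting $\La\uparrow\Z^d$ proves left-continuity. Finally, $\beta_c>0$ because the Gibbs state is unique at high temperature, and $m^*$ vanishes on $(0,\beta_c)$. Hence $m^*(\beta_c)=0$. \qed

\section{Random couplings: proof of Theorem \ref{theo:random}}\label{sec:random}
For each realisation of $J$, we define $\mu^0$, $\mu^+$, the currents and the configurations as before. Ginibre's inequalities, Lemmas \ref{lem:MMP} and \ref{lem:boundary}, and the formulas \eqref{moments}, \eqref{concentration}, \eqref{lawP}, \eqref{convexity} and \eqref{cutbound} use neither translation invariance nor connectedness. They hold conditionally on $J$.

We now let $\PP$, $\QQ_\La$, $\en(\mu^\#)$ and $\delta$ denote the averages over $J$. Then $\PP$ is translation invariant, and $\E[J(\partial\La)]=o(|\La|)$. We go through the remaining steps.
\begin{itemize}
\item In Lemma \ref{lem:concentration}, the covariance of $u_0$ and $u_x$ under $\mu^+$ is bounded, and tends to $0$ for each $J$. By dominated convergence and stationarity, $\E[V_\La]=o(|\La|^2)$.
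\item Lemma \ref{lem:drift} applies to the averaged law. The contribution of the loops on a given edge vanishes for each $J$, so Lemma \ref{lem:excess} holds.
\item The kernel $\Flip_\La$ does not depend on $J$. By joint convexity of the relative entropy, \eqref{convexity} holds for the averaged laws with the bound $4\beta\,\E[J(\partial\La)]$. Under the averaged $\QQ_\La$, the wirings are still independent and uniform given the strands, so Lemma \ref{lem:extensive} is unchanged.
\item Every line lies in an infinite component of the graph, so two lines lie in the same component. In Claim \ref{claim:meet}, we may therefore add to the event $A$ the condition that $J_{x_ix_{i+1}}>0$ for all $i$, and make the modification conditionally on $J$. Lemma \ref{lem:positive} and Proposition \ref{prop:alone} follow.
\item The proof of Proposition \ref{prop:delta} is unchanged, with $b_\La$ depending on $J$ and with $V_\La$ replaced by $\E[V_\La]$.
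\end{itemize}
Hence $\delta=0$ for every $\beta$. Taking expectations in the derivation of \eqref{pressure} shows that the quenched pressure exists and is continuously differentiable.

By \eqref{Ginibre} and stationarity, $\delta=0$ implies that almost surely $\mu^0(\sigma_x\bs_y)=\mu^+(\sigma_x\bs_y)$ on all edges. Let $q$ be neutral. If its total charge on each component is zero, Lemma \ref{lem:MMP}(3) gives $\mu^0(\sigma^q)=\mu^+(\sigma^q)$. Otherwise, at least two components have a non-zero total charge, and one of them is finite. Every Gibbs state is invariant under rotating the spins of a finite component, so both expectations vanish. \qed

\appendix
\section{Proof of Lemma \ref{lem:MMP}}\label{sec:annex}
We follow the duplication method of \cite{Gin,MMP}. We write $q\theta:=\sum_xq(x)\theta_x$.

\begin{claim}\label{claim:dup}
Let $\theta,\theta'$ be independent, with laws $\mu^+$ and $\mu$. For all charges $q,r$ and all $c,\lambda\in\R$,
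\begin{equation}\label{dup}
\E\Big[\big(\cos(q\theta)-\cos(q\theta'-c)\big)\,e^{\lambda\cos(r\theta)\cos(r\theta')}\Big]\geq0.
\end{equation}
\end{claim}
\begin{proof}
It is enough to prove \eqref{dup} for $\mu^+_\La\otimes\mu^\tau_\La$, where $\La$ contains the supports of $q$ and $r$. We then average over $\tau$ with the law $\mu$, and let $\La\uparrow\Z^d$.

If $\alpha,\alpha'$ are independent and uniform on $(\R/2\pi\Z)^\La$, then so are $\theta=\alpha-\alpha'$ and $\theta'=\alpha+\alpha'$. For any charge $m$ in $\La$ and any $c\in\R$,
\begin{align*}
\cos(m\theta)+\cos(m\theta'-c)&=2\cos(m\alpha-c/2)\cos(m\alpha'-c/2),\\
\cos(m\theta)-\cos(m\theta'-c)&=2\sin(m\alpha-c/2)\sin(m\alpha'-c/2),\\
\cos(m\theta)\cos(m\theta')&=\tfrac12\cos(2m\alpha)+\tfrac12\cos(2m\alpha').
\end{align*}
The exponent in the joint Gibbs weight is a sum of terms of the first type, with non-negative coefficients. We expand its exponential. By the other two identities, the expectation in \eqref{dup} becomes a series with non-negative coefficients of integrals $\iint f(\alpha)f(\alpha')\,d\alpha\,d\alpha'$, where $f$ is real. Each of these is a square.
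\end{proof}

Taking $\lambda=0$ and optimising over $c$ proves (1).

For (2), suppose that $\mu^+$ is a non-trivial convex combination of two Gibbs states. By (1), each of them must give the value $\mu^+(\sigma^q)$ to every $\sigma^q$, so both are equal to $\mu^+$. Thus $\mu^+$ is extremal, which is equivalent to tail triviality \cite[Chapter 7]{Geo}.

For (3), let $G$ be the set of charges $q$ such that $\mu(\cos q\theta)=\mu^+(\cos q\theta)$. By (1), we have $\mu(\sigma^q)=\mu^+(\sigma^q)$ for all $q\in G$.

Let $q\in G$, and let $r=\1_x-\1_y$ for an edge $\{x,y\}$. For $c=0$, the left-hand side of \eqref{dup} is a non-negative function of $\lambda$ that vanishes at $0$. Its derivative at $0$ is therefore zero, that is,
$$
\mu^+(\cos q\theta\cos r\theta)\,\mu(\cos r\theta)=\mu^+(\cos r\theta)\,\mu(\cos q\theta\cos r\theta).
$$
By assumption, $\mu(\cos r\theta)=\mu^+(\cos r\theta)$. This number is positive, since by Ginibre's inequalities it is at least its value for the single edge $\{x,y\}$. Hence the two states give the same mean to
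$$
2\cos q\theta\cos r\theta=\cos((q+r)\theta)+\cos((q-r)\theta).
$$
By (1), they give the same mean to each term, so $q\pm r\in G$. Since $0\in G$, the statement follows by induction. \qed

\begin{thebibliography}{GPPS22}

\bibitem[ADS15]{ADS} M.~Aizenman, H.~Duminil-Copin, and V.~Sidoravicius. Random currents and continuity of Ising model's spontaneous magnetization. \emph{Comm. Math. Phys.}, 334:719--742, 2015.

\bibitem[BFL77]{BFL} J.~Bricmont, J.-R. Fontaine, and L.~J. Landau. On the uniqueness of the equilibrium state for plane rotators. \emph{Comm. Math. Phys.}, 56:281--296, 1977.

\bibitem[Bod06]{Bod} T.~Bodineau. Translation invariant Gibbs states for the Ising model. \emph{Probab. Theory Related Fields}, 135:153--168, 2006.

\bibitem[CSW23]{CSW} N.~Chandgotia, S.~Sheffield, and C.~Wolfram. Large deviations for the 3D dimer model. arXiv:2304.08468, 2023.

\bibitem[EHL21]{EHL} M.~Erbar, M.~Huesmann, and T.~Lebl\'e. The one-dimensional log-gas free energy has a unique minimizer. \emph{Comm. Pure Appl. Math.}, 74:615--675, 2021. arXiv:1812.06929.

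\bibitem[EL23]{EL} D.~van Engelenburg and M.~Lis. An elementary proof of phase transition in the planar XY model. \emph{Comm. Math. Phys.}, 399:85--104, 2023.

\bibitem[ES02]{ES} A.~C.~D. van Enter and S.~B. Shlosman. First-order transitions for $n$-vector models in two and more dimensions: rigorous proof. \emph{Phys. Rev. Lett.}, 89:285702, 2002.

\bibitem[FP83]{FP} J.~Fr\"ohlich and C.-E. Pfister. Spin waves, vortices, and the structure of equilibrium states in the classical XY model. \emph{Comm. Math. Phys.}, 89:303--327, 1983.

\bibitem[FSS76]{FSS} J.~Fr\"ohlich, B.~Simon, and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.}, 50:79--95, 1976.

\bibitem[Geo11]{Geo} H.-O. Georgii. \emph{Gibbs measures and phase transitions}. De Gruyter, second edition, 2011.

\bibitem[Gin70]{Gin} J.~Ginibre. General formulation of Griffiths' inequalities. \emph{Comm. Math. Phys.}, 16:310--328, 1970.

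\bibitem[GPPS22]{GPPS} T.~S. Gunaratnam, C.~Panagiotis, R.~Panis, and F.~Severo. Random tangled currents for $\varphi^4$: translation invariant Gibbs measures and continuity of the phase transition. arXiv:2211.00319, 2022.

\bibitem[Leb77]{Leb} J.~L. Lebowitz. Coexistence of phases in Ising ferromagnets. \emph{J. Stat. Phys.}, 16:463--476, 1977.

\bibitem[LR69]{LR} O.~E. Lanford and D.~Ruelle. Observables at infinity and states with short range correlations in statistical mechanics. \emph{Comm. Math. Phys.}, 13:194--215, 1969.

\bibitem[McC97]{McC} R.~J. McCann. A convexity principle for interacting gases. \emph{Adv. Math.}, 128:153--179, 1997.

\bibitem[MMP78]{MMP} A.~Messager, S.~Miracle-Sol\'e, and C.-E. Pfister. Correlation inequalities and uniqueness of the equilibrium state for the plane rotator ferromagnetic model. \emph{Comm. Math. Phys.}, 58:19--29, 1978.

\bibitem[Rao20]{Rao} A.~Raoufi. Translation-invariant Gibbs states of the Ising model: general setting. \emph{Ann. Probab.}, 48:760--777, 2020.

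\bibitem[She05]{She} S.~Sheffield. Random surfaces. \emph{Ast\'erisque}, 304, 2005.

\end{thebibliography}

\end{document}
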